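# Uniqueness of the inviscid limit measure for the Benjamin–Ono and Korteweg–de Vries equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Benjamin–Ono equation is a model for long internal waves. If one adds a viscosity $\alpha$ and a smooth random force of size $\sqrt\alpha$, the stationary measures converge, along subsequences $\alpha\to0$, to invariant measures on $C^\infty(\mathbb T)$. We prove that there is only one limit, as soon as the force acts on $\cos x$ and $\sin x$. Moreover, the law at time $t$ of every smooth solution converges to this measure when $\alpha\to0$ and $\alpha t\to\infty$. We obtain the same conclusions for the KdV equation with a non-degenerate force, under a mild lower bound on its coefficients. For such forces this answers a question of Kuksin and Piatnitski. The proof establishes the ergodicity of an averaged equation in Birkhoff coordinates.

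## 1. Introduction

### The problem and statement of the main result

The Benjamin–Ono (BO) equation
$$\partial_tu+\mathcal H\partial_x^2u+u\partial_xu=0\tag{1.1}$$
is a model for long internal waves. Here $\mathcal H$ is the Fourier multiplier $-i\,\mathrm{sgn}$, the variable $x$ belongs to $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $u$ is real with zero mean.

This equation has many invariant measures. Deng, Tzvetkov and Visciglia [2, 3] obtained Gaussian type measures from its conservation laws. Gérard and Kappeler [5] constructed global Birkhoff coordinates, in which the flow rotates each coordinate. Tzvetkov [24] used them to produce a large family of invariant measures. One would like to know whether weak damping and forcing select one of these measures.

The fluctuation-dissipation method of Kuksin and Shirikyan [11, 17] makes the question precise. Consider the stochastic Benjamin–Ono–Burgers (BOB) equation
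$$\partial_tu+\mathcal H\partial_x^2u+u\partial_xu=\alpha\partial_x^2u+\sqrt\alpha\,\eta,\qquad \eta=\frac d{dt}\sum_{m\ne0}b_m\beta_m(t)e_m(x).\tag{1.2}$$
Here $\alpha\in(0,1)$, the $\beta_m$ are independent Brownian motions and $(e_m)$ is the real trigonometric basis. We always assume that $\sum m^{2s}b_m^2<\infty$ for every $s$.

Sy [22] proved that the stationary measures of (1.2) converge, along subsequences $\alpha\to0$, to invariant measures of (1.1) carried by smooth functions. The argument is one of compactness, and it does not say whether the limit depends on the subsequence.

Kuksin and Piatnitski [16] raised this question for KdV, as a model for the Eulerian limit of the two-dimensional Navier–Stokes equations. They reduced it to the uniqueness of the stationary measure of an averaged equation for the actions. Kuksin [12] lifted that equation to a regular *effective equation* and announced an application to stationary solutions. We know of no proof that its stationary measure is unique; see the discussion in [13]. Such results are available for weakly nonlinear equations, whose Hamiltonian limit is linear [8, 15]. For finite-dimensional models, see [14, 23].

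Our main deterministic tool concerns the Birkhoff map $\Phi$ of the BO equation, which takes values in the sequence spaces $X^s$ defined below. We call a smooth map between Banach spaces *tempered* if the map and each of its derivatives are bounded by polynomials in the norm of the argument.

**Lemma 1.1.** *The map $\Phi:H^s\to X^s$ is tempered for every integer $s\ge1$. Its inverse $\Psi:X^s\to H^s$ is tempered for every integer $s\ge4$.*

Our main result is the following. The space $H^\infty$ of smooth functions with zero mean carries its Fréchet topology.

**Theorem 1.2.** *Suppose that $b_1b_{-1}\neq0$. There is a probability measure $\mu$ on $H^\infty$, invariant under the flow of (1.1), with the following properties.*

1. *If $\mu_\alpha$ is any stationary measure of (1.2), then $\mu_\alpha\to\mu$ weakly in $H^\infty$ as $\alpha\to0$.*
2. *Let $\alpha_j\to0$ and $\alpha_jt_j\to\infty$. Let $u_j$ solve (1.2) with $\alpha=\alpha_j$, and suppose that the laws of $u_j(0)$ are tight in $H^\infty$. Then the law of $u_j(t_j)$ converges weakly to $\mu$.*
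3. *The measure $\Phi_*\mu$ is the only rotation invariant stationary measure of the effective equation (3.8). The measure $\mu$ is translation invariant, and it depends on the force only through the numbers $b_m^2+b_{-m}^2$.*

There is no smallness assumption, and two Brownian motions suffice. Part 2 concerns the whole solution at a given time, with no averaging in time. Arguing by contradiction, it gives mixing uniformly in the viscosity.

**Corollary 1.3.** *Let $K\subset H^\infty$ be compact, $f\in C_b(H^\infty)$ and $\varepsilon>0$. There are $\alpha_0,T>0$ such that $|\mathbb Ef(u(t))-\int f\,d\mu|<\varepsilon$ whenever $\alpha<\alpha_0$, $t\ge T/\alpha$ and $u(0)\in K$.*

The time scale $1/\alpha$ cannot be shortened. Indeed, $u(0)=0$ gives $\mathbb E\|u(t)\|^2\le\alpha t\sum b_m^2$, while we shall see that $\mu(\{0\})=0$.

The method also applies to the damped-driven KdV equation
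$$\partial_tu+\partial_x^3u-6u\partial_xu=\alpha\partial_x^2u+\sqrt\alpha\,\eta.\tag{1.3}$$

**Theorem 1.4.** *Suppose that $|b_m|\ge c\exp(-|m|^\varkappa)$ for all $m$, with $c>0$ and $0<\varkappa<2$. Then the conclusions of Theorem 1.2 hold for (1.3), with the flow and the Birkhoff map of KdV.*

This hypothesis allows forces that are analytic in $x$. We do not treat KdV forces with faster decay, and we obtain no rate of convergence.

The proof has three steps. First, we derive the effective equation. Since $\Phi$ commutes with translations, it is a semilinear heat equation. For BO, an exact formula for $\hat u(1)$ shows that the two forced modes suffice to avoid resonances. Second, we prove that the actions mix under the effective equation. The same formula shows that the averaged noise can move each action separately. Third, we show that the noise randomizes the angles within a time of order $\alpha^{-1/3}$.

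Several ideas come from earlier work. The form of the effective equation is Kuksin's [12]. The passage from its mixing to convergence uniform in time follows Huang and Kuksin [8]. We use asymptotic coupling as in [7], equicontinuity as in [18], and occupation estimates in the spirit of [21]. The feedback for KdV is modelled on the Lebeau–Robbiano scheme [19].

### Notation

We set $\langle f|g\rangle=\frac1{2\pi}\int f\bar g$ and $\hat f(n)=\langle f|e^{inx}\rangle$. The space $H^s$ consists of real functions with zero mean, with $\|u\|_s^2=\sum|n|^{2s}|\hat u(n)|^2$ and $\|\cdot\|=\|\cdot\|_0$. We take $e_m=\sqrt2\sin mx$ for $m>0$ and $e_m=\sqrt2\cos mx$ for $m<0$.

The real Hilbert space $X^s$ consists of complex sequences $v=(v_n)_{n\ge1}$, with $\|v\|_s^2=\sum n^{2s+1}|v_n|^2$. We put $X^\infty=\bigcap X^s$ and $\partial v=(inv_n)$. The projection onto frequencies at most $N$ is $\pi_N$.

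The torus $\mathbb T^\infty$, with Haar measure $d\theta$, acts by the rotations $R_\theta v=(e^{i\theta_n}v_n)$. In $k\cdot\theta$ and $k\cdot\omega$, the letter $k$ denotes a nonzero, finitely supported sequence of integers. The letter $P$ denotes positive polynomials, which may change from line to line.

The substitution $u\mapsto-\frac12u(t,-x)$ turns (1.1) into $\partial_tu=\mathcal H\partial_x^2u-\partial_x(u^2)$ and replaces $b_m$ by $\pm b_m/2$. We use this normalization from now on.

### Some known results

Let $\Pi$ be the projection onto nonnegative frequencies. On its range, put $D=-i\partial_x$, $Sf=e^{ix}f$, $T_uf=\Pi(uf)$ and $L_u=D-T_u$. The following facts are proved in [5], and the analyticity in (B3) is proved in [6].

**(B1)** The self-adjoint operator $L_u$ has simple eigenvalues $\lambda_0<\lambda_1<\cdots$. The gaps $\gamma_n=\lambda_n-\lambda_{n-1}-1$ are nonnegative, and
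$$\lambda_n=n-\sum_{p>n}\gamma_p,\qquad\|u\|^2=2\sum n\gamma_n.$$
There is a unique orthonormal eigenbasis $(f_n)$ with $\langle1|f_0\rangle>0$ and $\langle Sf_{n-1}|f_n\rangle>0$. If $\gamma_n=0$, then $f_n=Sf_{n-1}$.

**(B2)** One has $\langle1|f_n\rangle=\sqrt{\kappa_n}\,\Phi_n(u)$, where $\Phi_0=1$, $|\Phi_n|^2=\gamma_n$ for $n\ge1$, and
$$\kappa_0=\prod_{p\ge1}\Big(1-\frac{\gamma_p}{\lambda_p-\lambda_0}\Big),\qquad \kappa_n=\frac1{\lambda_n-\lambda_0}\prod_{p\ge1,\,p\ne n}\Big(1-\frac{\gamma_p}{\lambda_p-\lambda_n}\Big).$$

**(B3)** For $s\ge0$, the map $\Phi=(\Phi_n)_{n\ge1}:H^s\to X^s$ is an analytic diffeomorphism. It is canonical: it sends the Hamiltonian field $\partial_x\nabla G$ to $\mathsf X_{G\circ\Psi}$, where $(\mathsf X_G)_n=i\,\partial G/\partial\bar v_n$. The BO flow becomes $\dot v_n=i\omega_nv_n$, with $\omega_n=\sum_{j<n}(2\lambda_j+1)$.

Translating $u$ by $y$ replaces $f_n$ by $e^{-iny}f_n(\cdot+y)$. Hence
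$$\Phi_n(u(\cdot+y))=e^{iny}\Phi_n(u).\tag{1.4}$$
Differentiating in $y$ gives
$$d\Phi(u)[u_x]=\partial\Phi(u),\qquad d\Phi(u)[u_{xx}]=\partial^2\Phi(u)-d^2\Phi(u)[u_x,u_x].\tag{1.5}$$

By [22], equation (1.2) is globally well posed in $H^s$ for each integer $s\ge2$. It has stationary measures, and all of them satisfy $\int\|u\|_s^2\,d\mu_\alpha\le C_s$ with $C_s$ independent of $\alpha$. They therefore form a tight family in $H^\infty$, and part 1 of Theorem 1.2 follows from part 2.

## 2. Deterministic estimates

Put $\Gamma=\sum\gamma_n\le\|u\|^2/2$. The intervals $I_p=(\lambda_{p-1}+1,\lambda_p)$ are disjoint and have total length $\Gamma$. For $p\ne n$, the interval $I_p$ is at distance at least $1$ from $\lambda_n$, and
$$1-\frac{\gamma_p}{\lambda_p-\lambda_n}=\exp\Big(-\int_{I_p}\frac{dx}{x-\lambda_n}\Big).$$
On each side of $\lambda_n$, these integrals add up to at most $\log(1+\Gamma)$ in absolute value. So every factor is at least $(1+\Gamma)^{-1}$, and
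$$(1+\Gamma)^{-1}\le\kappa_0\le1,\qquad(1+\Gamma)^{-2}\le n\kappa_n\le1+\Gamma\quad(n\ge1).\tag{2.1}$$

### Conservation laws

Let $\mathcal Lg=dg[u_{xx}]+\frac12\sum b_m^2\,d^2g[e_m,e_m]$. The next lemma is a version of the estimates of [22].

**Lemma 2.1.** *Let $s,q\ge1$ be integers. There is a polynomial functional $\mathcal E$, depending only on the gaps, such that*
$$(1+\|u\|_s)^q\le\mathcal E(u),\qquad\mathcal L\mathcal E\le-c\mathcal E+C.$$
*Moreover, $\|u\|_s\le P(\|\Phi(u)\|_s)$.*

*Proof.* Since $L_u1=-\Pi u$, we have
$$E_n(u):=\|L_u^n\Pi u\|^2=\sum_{p\ge0}\lambda_p^{2n+2}\kappa_p|\Phi_p|^2.$$
By (2.1), $E_n\le P(\|\Phi(u)\|_n)$.

Write $L_u^n\Pi u=D^n\Pi u+Q(u)$. Each term of $Q$ has some degree $j\ge2$ and contains $n+1-j$ derivatives. We apply Hölder's inequality, the $L^p$ boundedness of $\Pi$, and the embedding $H^{1/2-1/(2j)}\subset L^{2j}$. They bound the $L^2$ norm of the term by $C\prod_i\|u\|_{\sigma_i}$, with $\sum\sigma_i\le n-\frac12$. Interpolation gives
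$$\tfrac14\|u\|_n^2-P(\|u\|)\le E_n\le\|u\|_n^2+P(\|u\|).$$
This proves the last assertion.

Translation invariance gives $dE_n[u_{xx}]=-d^2E_n[u_x,u_x]$. The same multilinear bounds then yield
$$dE_n[u_{xx}]\le-\|u\|_{n+1}^2+(1+\|u\|_{n+1})^{2-\frac1{2n+2}}P(\|u\|),$$
$$|d^2E_n[e_m,e_m]|\le m^{2n}(1+\|u\|_n)^2P(\|u\|).$$
Hence $\mathcal LE_n\le-\frac12\|u\|_{n+1}^2+P(\|u\|)$. A direct computation gives $\mathcal L(1+\|u\|^2)^l\le-l(1+\|u\|^2)^l+C_l$.

Take $2n>sq$, and then $l$ and $A$ large. By interpolation, a multiple of $E_n+A(1+\|u\|^2)^l$ has the required properties. ∎

### The first Fourier mode

Set
$$s_n=\langle Sf_{n-1}|f_n\rangle,\qquad\xi_n=\langle uSf_{n-1}|1\rangle,\qquad Z_j=\langle f_j|Sf_j\rangle.$$

**Lemma 2.2.** *Let $u\in H^1$.*

1. *The number $s_n$ depends only on the gaps, and $s_n\ge1/P(\|u\|)$.*
2. *One has $\hat u(1)=\sum_{j\ge0}Z_j$ and $Z_j=-\rho_j\overline{\Phi_j}\Phi_{j+1}$, where $\rho_j\ge1/P(\|u\|)$ depends only on the gaps.*
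3. *If $\gamma_n=0$ and $\Phi_{n-1}\ne0$, then $d\Phi_n(u)$ does not vanish on both $e_1$ and $e_{-1}$.*

*Proof.* As in [5], the identity $L_uS=SL_u+S-\langle uS\,\cdot\,|1\rangle1$ gives
$$(\lambda_p-\lambda_{n-1}-1)\langle Sf_{n-1}|f_p\rangle=-\xi_n\langle1|f_p\rangle.\tag{2.2}$$
Taking $p=n$, we find $\xi_n=-s_n\overline{\Phi_n}/\sqrt{\kappa_n}$. If $\gamma_n=0$, both sides vanish, as one sees by taking $p=0$.

For $p\ne n$ we have $|\lambda_p-\lambda_{n-1}-1|\ge1$. Parseval's identity for $Sf_{n-1}$ gives
$$s_n^{-2}=1+\frac{\gamma_n}{\kappa_n}\sum_{p\ne n}\frac{\kappa_p|\Phi_p|^2}{(\lambda_p-\lambda_{n-1}-1)^2}\le1+\frac{\gamma_n}{\kappa_n}.$$
Together with (2.1), this proves part 1.

Taking $p=n-1=j$ in (2.2), we get $\overline{Z_j}=\xi_{j+1}\langle1|f_j\rangle$. These numbers add up to $\langle uS1|1\rangle=\hat u(-1)$. Part 2 follows, with $\rho_j=s_{j+1}\sqrt{\kappa_j/\kappa_{j+1}}$.

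If $\gamma_n=0$, then $\langle f_n|1\rangle=0$. First order perturbation theory gives
$$\sqrt{\kappa_n}\,d\overline{\Phi_n}[h]=\sum_{p\ne n}\frac{\langle T_hf_n|f_p\rangle\langle f_p|1\rangle}{\lambda_p-\lambda_n}.$$
The right side is complex linear in $h$. For $h=e^{-ix}$ we have $T_hf_n=f_{n-1}$, so it equals $-\langle f_{n-1}|1\rangle\ne0$. ∎

Since $d\lambda_j[h]=-\langle h\,|\,|f_j|^2\rangle$, every finite real sequence $(c_j)$ satisfies
$$\sum_{m=\pm1}\Big(\sum_jc_j\,d\lambda_j[e_m]\Big)^2=2\Big|\sum_jc_jZ_j\Big|^2.\tag{2.3}$$

### Proof of Lemma 1.1

We prove in the Appendix that $\Phi:H^1\to X^1$ is tempered. The identity $\partial\Phi(u)=d\Phi(u)[u_x]$ then gives the first assertion by induction on $s$.

Let $u\in H^4$. By (1.4),
$$d\Phi_n(u)[g(\cdot+y)]=e^{iny}\,d\Phi_n(u(\cdot-y))[g].$$
Differentiating three times at $y=0$ gives $\|d\Phi(u)[\partial_x^3g]\|_{-2}\le P(\|u\|_4)\|g\|_1$. Thus $d\Phi(u):H^{-2}\to X^{-2}$ has norm at most $P(\|u\|_4)$.

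For a finitely supported sequence $w$, put $G=\operatorname{Re}\sum\bar w_n\Phi_n$. By duality, $\|\nabla G\|_2\le P(\|u\|_4)\|w\|_1$. By (B3), $d\Phi(u)[\partial_x\nabla G]=iw/2$. Hence $d\Phi(u)^{-1}:X^1\to H^1$ has norm at most $P(\|u\|_4)$.

The formula for the derivatives of an inverse function and Lemma 2.1 now bound each $d^l\Psi(v):(X^1)^l\to H^1$ by $P(\|v\|_4)$. By (1.4),
$$\partial_x^3\Psi(v)=d\Psi[\partial^3v]+3d^2\Psi[\partial v,\partial^2v]+d^3\Psi[\partial v,\partial v,\partial v].$$
So $\Psi:X^4\to H^4$ is tempered. The identity $\partial_x\Psi(v)=d\Psi(v)[\partial v]$ gives the higher values of $s$. ∎

## 3. The stochastic BOB equation in Birkhoff coordinates

In Sections 3–5, the particular structure of BO is used only to obtain (C1) and (C2) below, and to prove Propositions 3.3(ii), 4.2 and 4.3. We replace these four ingredients for KdV in Section 6.

### Probabilistic estimates

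We use the slow time $\tau=\alpha t$ and write $v^\alpha=\Phi(u)$. Functions of $u$ are also regarded as functions of $v$. A smooth rotation invariant function $g$ is conserved by the Hamiltonian flow, so Itô's formula reads
$$dg=\mathcal Lg\,d\tau+dM,\qquad d\langle M\rangle=q_g\,d\tau,\qquad q_g=\sum b_m^2(dg[e_m])^2.\tag{3.1}$$
For deterministic data, Lemma 2.1 therefore gives
$$\mathbb E\,\mathcal E(u(\tau))\le e^{-c\tau}\mathcal E(u(0))+C,\qquad\mathbb P\Big(\sup_{\tau\le T}\mathcal E(u(\tau))>R\Big)\le\frac{\mathcal E(u(0))+CT}R.\tag{3.2}$$
Consequently, for any family of initial laws that is tight in $X^\infty$, the following hold.

**(C1)** The laws of $v^\alpha(\tau)$, for all $\alpha$ and all $\tau\ge0$, form a tight family in $X^\infty$.

**(C2)** For any $T,\varepsilon>0$ there is a compact rotation invariant set $K\subset X^\infty$ which, for every $\alpha$, contains $v^\alpha([0,T])$ with probability at least $1-\varepsilon$.

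By (1.5), the process $v^\alpha$ satisfies
$$dv=\big(i\alpha^{-1}\omega(v)v+\partial^2v+F(v)\big)d\tau+\sum_mB_m(v)\,d\beta_m,$$
where $u=\Psi(v)$ and
$$F(v)=-d^2\Phi(u)[u_x,u_x]+\tfrac12\sum_m b_m^2\,d^2\Phi(u)[e_m,e_m],\qquad B_m(v)=b_m\,d\Phi(u)[e_m].$$
For $s\ge4$, the maps $F:X^s\to X^{s-1}$ and $B:X^s\to\ell^2(X^s)$ are smooth. For BO they are tempered, by Lemma 1.1.

We remove the fast rotation by setting
$$\theta^\alpha(\tau)=\alpha^{-1}\int_0^\tau\omega(v^\alpha),\qquad a^\alpha=R_{-\theta^\alpha}v^\alpha.$$
Then $\omega(a^\alpha)=\omega(v^\alpha)$ and, dropping the superscript,
$$da=\big(\partial^2a+R_{-\theta}F(R_\theta a)\big)d\tau+\sum_mR_{-\theta}B_m(R_\theta a)\,d\beta_m.\tag{3.3}$$

**Lemma 3.1.** *Let $a^j\to a$ in $C([0,T];X^\infty)$, let $\delta_j\to0$, and put $\theta^j(\tau)=\delta_j^{-1}\int_0^\tau\omega(a^j)$. If $k\cdot\omega(a)\ne0$ almost everywhere, then for every continuous $G$,*
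$$\int_0^Te^{ik\cdot\theta^j}G(\tau,a^j)\,d\tau\to0.$$
*If the hypothesis holds for every $k$, then for every continuous $G$,*
$$\int_0^TG(\tau,\theta^j,a^j)\,d\tau\to\int_0^T\!\!\int G(\tau,\theta,a)\,d\theta\,d\tau.$$

*Proof.* Approximate $G(\tau,a(\tau))$ in $L^1$ by $\varphi(\tau)\,k\cdot\omega(a(\tau))$, with $\varphi\in C^1$. An integration by parts shows that $\int\varphi\,(k\cdot\omega(a^j))\,e^{ik\cdot\theta^j}d\tau=O(\delta_j)$. This proves the first assertion. The second follows from the Stone–Weierstrass theorem, because the paths lie in a common compact set. ∎

**Lemma 3.2.** *Let $\sigma$ be the exit time of $v^\alpha$ from a compact set $K\subset X^\infty$. Put $p_n=\sum_m|B_m(v)_n|^2$ and $\psi_\varepsilon(x)=(1-|x|/\varepsilon)_+$. Let $g$ be real, smooth on $X^1$ and rotation invariant. For $0<\varepsilon<1/2$,*
$$\mathbb E\int_0^{T\wedge\sigma}\mathbf 1_{\{|v_n|^2\le\varepsilon\}}\,p_n\,d\tau\le\frac C{|\log\varepsilon|},\tag{3.4}$$
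$$\mathbb E\int_0^{T\wedge\sigma}\psi_\varepsilon(g)\,q_g\,d\tau\le C\varepsilon.\tag{3.5}$$
*The constant is independent of $\alpha$, $\varepsilon$ and the initial data. For BO, (3.4) also holds when $K$ is a ball of $X^4$.*

*Proof.* Before time $\sigma$, the process $|v_n|^2$ has drift $p_n+O(|v_n|)$. Its quadratic variation has density at most $4|v_n|^2p_n$, and $p_n$ is bounded.

Let $\varphi(0)=0$ and $\varphi'(x)=\chi(\log x/\log\varepsilon)$. Here $\chi$ is smooth and nondecreasing, equal to $0$ below $1/2$ and to $1$ above $1$. Then $\varphi'=1$ on $[0,\varepsilon]$, $\varphi'=0$ beyond $\sqrt\varepsilon$, and $|x\varphi''|\le C/|\log\varepsilon|$. Itô's formula gives
$$\mathbb E\int_0^{T\wedge\sigma}\varphi'(|v_n|^2)\,p_n\,d\tau\le\sqrt\varepsilon+C\varepsilon^{1/4}+C/|\log\varepsilon|,$$
which proves (3.4). For (3.5), apply Itô's formula to $\varphi(g)$, where $\varphi''=\psi_\varepsilon$ and $|\varphi'|\le\varepsilon$. ∎

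### Absence of resonances

Put $\bar q_k(z)=\int q_{k\cdot\omega}(R_\theta z)\,d\theta$, and define the rotation invariant set
$$\mathcal G=\{z\in X^\infty:\ z_n\ne0,\ \ k\cdot\omega(z)\ne0,\ \ \bar q_k(z)>0\ \text{ for all }n,k\}.$$

**Proposition 3.3.** *Let $\alpha_j\to0$, and suppose that the initial laws are tight.*

*(i) The processes $a^j=a^{\alpha_j}$ are tight in $C(\mathbb R_+;X^\infty)$.*

*(ii) Every limit $a$ in law satisfies, almost surely, $a(\tau)\in\mathcal G$ for almost all $\tau$.*

*Proof.* Stop (3.3) at the exit from the set $K$ of (C2). Its coefficients are then bounded in every $X^s$, and Kolmogorov's criterion gives (i).

*The gaps do not vanish.* Let $\sigma$ be the exit time from a closed ball of $X^4$, and put
$$J_n(\varepsilon)=\sup_{\alpha,\,u(0)}\mathbb E\int_0^{T\wedge\sigma}\mathbf 1_{\{|\Phi_n|^2\le\varepsilon\}}\,d\tau.$$
The ball is compact in $X^1$. By Lemma 2.2(3), for each $\delta>0$, the function $p_n$ is bounded below on the part of the ball where $|\Phi_{n-1}|^2\ge\delta$ and $\gamma_n$ is small enough. So (3.4) gives $\limsup_{\varepsilon\to0}J_n(\varepsilon)\le J_{n-1}(\delta)$.

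Since $J_0(\delta)=0$ for $\delta<1$, induction shows that $J_n(\varepsilon)\to0$. Choose any functional $\mathcal E\ge\|v\|_4$ from Lemma 2.1. By (3.2), for every $A$,
$$\lim_{\varepsilon\to0}\ \sup_{\alpha,\ \mathcal E(u(0))\le A}\ \mathbb E\int_0^T\mathbf 1_{\{\gamma_n<\varepsilon\}}\,d\tau=0.\tag{3.6}$$
The integral is a lower semicontinuous function of the path. Hence $a_n\ne0$ almost everywhere, for every $n$.

*The frequencies are non-resonant.* By Skorokhod's theorem, we may assume that $a^j\to a$ almost surely. Suppose that $g$ is as in Lemma 3.2, and that a continuous function $\underline q\ge0$ satisfies, for every $\varepsilon$,
$$\liminf_j\int_0^T\psi_\varepsilon(g(a^j))\,q_g(v^{\alpha_j})\,d\tau\ \ge\ \int_0^T\psi_\varepsilon(g(a))\,\underline q(a)\,d\tau.\tag{3.7}$$
By (3.5) and (C2), the integrals on the left tend to $0$ in probability as $\varepsilon\to0$, uniformly in $j$. It follows that $\underline q(a)=0$ almost everywhere on $\{g(a)=0\}$.

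Now take $g=k\cdot\omega=\sum_lc_l(2\lambda_l+1)$. The numbers $c_l=\sum_{n>l}k_n$ are not all zero. By (2.3), $q_g\ge c|\sum c_lZ_l|^2$ with $c>0$.

By Lemma 2.2(2), $Z_l\circ R_\theta=e^{i(\theta_{l+1}-\theta_l)}Z_l$, with the convention $\theta_0=0$. For $l\ne l'$, the product $Z_l\overline{Z_{l'}}$ thus oscillates with frequency $2(\lambda_l-\lambda_{l'})$, which never vanishes. The first part of Lemma 3.1 gives (3.7) with
$$\underline q=c\sum c_l^2|Z_l|^2.$$
This function is positive when all the coordinates are nonzero, so $k\cdot\omega(a)\ne0$ almost everywhere. Finally, $\bar q_k\ge\underline q$. ∎

### The effective equation

Let $W$ be a cylindrical Wiener process on the real Hilbert space $\mathcal U=L^2(\mathbb T^\infty;\ell^2)$. Following [12], define
$$\bar F(v)=\int R_{-\theta}F(R_\theta v)\,d\theta,\qquad\bar B(v)\phi=\int\sum_m\phi_m(\theta)\,R_{-\theta}B_m(R_\theta v)\,d\theta\quad(\phi\in\mathcal U).$$
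The effective equation is
$$dv=\big(\partial^2v+\bar F(v)\big)d\tau+\bar B(v)\,dW.\tag{3.8}$$
Its coefficients satisfy
$$R_\vartheta\bar F(v)=\bar F(R_\vartheta v),\qquad R_\vartheta\bar B(v)\phi=\bar B(R_\vartheta v)\,\phi(\cdot+\vartheta).\tag{3.9}$$

**Proposition 3.4.** *For each initial point in $X^\infty$, equation (3.8) has a unique solution. It is global and continuous in $X^\infty$. The solutions define a Feller semigroup $\mathfrak P_\tau$ on $X^\infty$ that commutes with rotations.*

*If $\alpha_j\to0$ and the laws of $v^{\alpha_j}(0)$ converge, then $a^{\alpha_j}$ converges in law to the solution of (3.8) with the limiting initial law.*

*Proof.* The orbits of the torus are compact. So $\bar F:X^4\to X^3$ and $\bar B:X^4\to\mathrm{HS}(\mathcal U,X^4)$ are locally Lipschitz. On each of an increasing sequence of open sets exhausting $X^4$, they agree with globally Lipschitz maps.

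The variational theory on the triple $X^5\subset X^4\subset X^3$ [20, Theorem 4.2.4] then gives a unique maximal solution in $X^4$. Its law is determined by the initial law.

Let $f$ be a smooth, compactly supported function of finitely many coordinates. Let $\mathcal A_\theta$ be the generator of (3.3) with $\theta$ frozen. The function $\mathcal A_\theta f(a)$ is continuous in $(\theta,a)$, and
$$f(a^j(\tau))-\int_0^\tau(\mathcal A_{\theta^j}f)(a^j)\,d\tau'$$
is a continuous local martingale. By Lemma 3.1 and Proposition 3.3, it converges along a subsequence to the same expression with $a$ in place of $a^j$ and $\int\mathcal A_\theta\,d\theta$ in place of $\mathcal A_{\theta^j}$.

The limit is a local martingale [9, Proposition IX.1.17], and $\int\mathcal A_\theta\,d\theta$ is the generator of (3.8). By the martingale representation theorem [1, Theorem 8.2], $a$ is a weak solution of (3.8). It is global and continuous in $X^\infty$, so the maximal solution has these properties too.

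Uniqueness in law gives convergence of the whole sequence. Since the initial points may depend on $j$, a diagonal argument gives the Feller property. Commutation with rotations follows from (3.9). ∎

Passing to the limit, we see that solutions of (3.8) satisfy (C1) and (C2), and lie in $\mathcal G$ at almost all times. For BO they also satisfy (3.2) and (3.6).

## 4. The stationary measure of the effective equation

Let $\mathcal C$ be the set of rotation invariant functions on $X^\infty$ that are bounded by $1$ and $1$-Lipschitz for $\|\cdot\|_4$. This class determines rotation invariant Borel measures.

**Theorem 4.1.** *Equation (3.8) has a unique rotation invariant stationary measure $\nu$ on $X^\infty$, and $\nu(\mathcal G)=1$. For $f\in\mathcal C$, we have $\mathfrak P_\tau f\to\int f\,d\nu$ as $\tau\to\infty$, uniformly on compact sets.*

We deduce it from two propositions.

**Proposition 4.2.** *For $f\in\mathcal C$ and $z\in X^\infty$,*
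$$\sup_{\tau\ge1}|\mathfrak P_\tau f(z')-\mathfrak P_\tau f(z)|\to0\quad\text{as }\|z'-z\|_4\to0.$$

**Proposition 4.3.** *Let $v$ solve (3.8) with $v(0)=z\in\mathcal G$, and let $r>0$. Then $\mathbb P(\|v(h)\|_4<r)>0$ for all sufficiently small $h>0$.*

*Proof of Theorem 4.1.* The Krylov–Bogolyubov argument and (C1) give a stationary measure. Its average $\nu$ over rotations is again stationary. Since solutions lie in $\mathcal G$ at almost all times, $\nu(\mathcal G)=1$.

Fix $f\in\mathcal C$ and put
$$\Delta(z,z')=\limsup_{\tau\to\infty}|\mathfrak P_\tau f(z)-\mathfrak P_\tau f(z')|.$$
By Proposition 4.2, $\Delta$ is continuous. Given $\varepsilon>0$, the same proposition gives $r>0$ such that $\Delta\le\varepsilon$ on $O=\{\|z\|_4<r,\ \|z'\|_4<r\}$.

Let $v,v'$ be independent solutions. By Fatou's lemma, $\Delta_\tau=\Delta(v(\tau),v'(\tau))$ is a bounded submartingale. Start the pair at $(z,z')$, and let $\mathfrak m$ be a limit point of its time-averaged laws. Then $\mathfrak m$ is stationary for the pair, and $\Delta(z,z')\le\int\Delta\,d\mathfrak m$.

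Now start the pair with law $\mathfrak m$. The submartingale $\Delta_\tau$ has constant first and second moments, so it is almost surely constant in time.

From any starting point, the pair visits $O$ with positive probability. Indeed, there is a time at which both components lie in $\mathcal G$ almost surely, and Proposition 4.3 applies from that time on. Therefore $\Delta\le\varepsilon$ holds $\mathfrak m$-almost everywhere, and $\Delta(z,z')\le\varepsilon$.

Thus $\Delta\equiv0$. Integrating in $z'$ against $\nu$ gives $\mathfrak P_\tau f(z)\to\int f\,d\nu$, and hence uniqueness. Proposition 4.2 makes the convergence uniform on compact sets. ∎

### Controls

The actions are not affected by a drift along the rotations. We may therefore use such a drift at no cost.

**Lemma 4.4.** *Let $v'$ start at $z'\in X^\infty$. Suppose that, before a stopping time $\sigma$, it solves (3.8) with the additional drift $\bar B(v')\phi+i\Omega v'$. Assume that $\phi$ and $\Omega$ are progressively measurable, that $\Omega$ is bounded with values in $\mathbb R^N$, and that $\int_0^\sigma\|\phi\|^2d\tau\le A$.*

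*Then there are a probability $\tilde{\mathbb P}$ equivalent to $\mathbb P$ and a process $\tilde v$ with the following properties.*

- *One has $\mathbb E|d\tilde{\mathbb P}/d\mathbb P-1|\le(e^A-1)^{1/2}$.*
- *Under $\tilde{\mathbb P}$, the process $\tilde v$ is a weak solution of (3.8) starting at $z'$.*
- *For $\tau<\sigma$, one has $\tilde v=R_{-\vartheta}v'$, where $\vartheta(\tau)=\int_0^\tau\Omega$.*

*Proof.* Set $\phi=0$ and $\Omega=0$ after $\sigma$. Girsanov's theorem gives $\tilde{\mathbb P}$, with the stated bound, under which $\tilde W=W+\int\phi\,d\tau$ is a Wiener process.

By (3.9), before time $\sigma$ the process $R_{-\vartheta}v'$ solves (3.8) driven by $\int O_\tau\,d\tilde W$. Here $O_\tau$ is the orthogonal operator $\phi\mapsto\phi(\cdot-\vartheta(\tau))$. This integral is again a Wiener process. Let $\tilde v$ be the global solution that it drives, and use pathwise uniqueness. ∎

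**Lemma 4.5.** *For BO, suppose that $\|v\|_4\le R$ and $\min_{n\le N}|v_n|\ge\delta$. Then every $y\in\mathbb C^N$ can be written as*
$$y=\bar B(v)\phi+i\Omega v,\qquad\|\phi\|+|\Omega|\le C(N,\delta,R)\|y\|_4,$$
*with $\phi\in\mathcal U$ and $\Omega\in\mathbb R^N$ depending continuously on $(v,y)$.*

*Proof.* Let $Y(v)=\widehat{\Psi(v)}(1)$. For $c\in\mathbb C$, the Hamiltonian field of $\operatorname{Re}(\bar c\,\hat u(1))$ is the constant function $\operatorname{Re}(ice^{ix})$. Since $b_1b_{-1}\ne0$, we can define $\phi$, supported on $m=\pm1$, by
$$\sum_{m=\pm1}\phi_m(\theta)b_me_m=\operatorname{Re}\big(ic\,e^{i(\theta_{j+1}-\theta_j)}e^{ix}\big).$$
Then $\|\phi\|\le C|c|$. The map $\Phi$ and the rotations are canonical. Therefore $\bar B(v)\phi=\mathsf X_G(v)$, where by Lemma 2.2(2)
$$G=\operatorname{Re}\Big(\bar c\int e^{-i(\theta_{j+1}-\theta_j)}\,Y\circ R_\theta\,d\theta\Big)=\operatorname{Re}(\bar cZ_j).$$
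Fix $v$ and $j<N$, and choose $\bar c=-i/Z_j(v)$. This number is bounded in terms of $\delta$ and $R$. Since $\rho_j$ is real, at the point $v$ we get
$$dG=\operatorname{Im}(dZ_j/Z_j)=d\arg v_{j+1}-d\arg v_j,$$
where the last term is absent for $j=0$.

Summing over $j<n$ shows that $\mathsf X_{\arg v_n}$ lies in the range of $\bar B(v)$, with a bounded control. The only nonzero component of this vector is the $n$-th, which equals $-v_n/(2|v_n|^2)$. Together with $iv_n$, it spans the $n$-th coordinate plane. ∎

We shall also use an energy inequality. Let $v$ solve (3.8), and let $v'=v+w$ solve it with the same noise and an additional drift $y$. Suppose that
$$\|\bar F(v')-\bar F(v)\|_3^2+\|\bar B(v')-\bar B(v)\|_{\rm HS}^2\le\Lambda\|w\|_4^2.\tag{4.1}$$
Itô's formula for the squared norm then gives, with $M$ a local martingale,
$$d\|w\|_4^2\le\big(-\|w\|_5^2+\Lambda\|w\|_4^2+2(w,y)_4\big)d\tau+dM.\tag{4.2}$$

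### Proof of Proposition 4.2

Let $v$ solve (3.8) with $v(0)=z$. Since $F$ and $B$ are tempered, (4.1) holds for $\|w\|_4\le1$ with $\Lambda=\Lambda(v)=C(1+\|v\|_4)^q$, where $C,q\ge1$. Choose $\mathcal E\ge\Lambda$ by Lemmas 2.1 and 1.1.

**Step 1: time averages.** The function $\mathcal E^2$ is dominated by another functional from Lemma 2.1. So $\mathcal E(v(\tau))$ is bounded in $L^2$, uniformly in $\tau$. Also, $\mathfrak P_1\mathcal E\le e^{-c}\mathcal E+C$.

The strong law for martingales with $L^2$-bounded increments therefore gives a constant $A_0$ such that, almost surely,
$$\limsup_{n\to\infty}\frac1n\sum_{j<n}\mathcal E(v(j))\le A_0.$$
Let $0\le g\le\mathcal E$ be a Borel function with $\int_0^1\mathfrak P_\tau g\,d\tau\le A+A'\mathcal E$. A second application of the strong law gives, almost surely,
$$\limsup_{T\to\infty}\frac1T\int_0^Tg(v)\,d\tau\le A+A'A_0.\tag{4.3}$$
For $g=\Lambda$, the upper limit is thus at most a constant $A_1$. Fix $N$ with $N^2\ge2A_1+4$.

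Let $\chi$ be the indicator function of $\{\|v\|_4\le R,\ \min_{n\le N}|v_n|\ge\delta\}$. By (3.2) and (3.6), we can choose $R$ and $\delta$ so that $\int_0^1\mathfrak P_\tau(1-\chi)\,d\tau\le\frac14$ on the set $\{\mathcal E\le4A_0\}$. Then, everywhere,
$$\int_0^1\mathfrak P_\tau(1-\chi)\,d\tau\le\frac14+\frac{\mathcal E}{4A_0}.$$
By (4.3), the time average of $\chi(v)$ has lower limit at least $1/2$. Hence, almost surely,
$$\Xi:=\sup_{T\ge0}\Big(T+\int_0^T\big(\Lambda(v)-N^2\chi(v)\big)d\tau\Big)<\infty.$$

**Step 2: coupling.** Let $\|z'-z\|_4<r\le\min(1,\delta/2)$. Let $v'=v+w$ start at $z'$ and solve (3.8) with the additional drift
$$y=-\tfrac12N^2\chi(v)\,\pi_Nw.$$
We run it until the time $\sigma=\inf\{\tau:\|w\|_4^2\ge r^2e^{-\tau}\}$.

Before $\sigma$, Lemma 4.5 applies at $v'$ whenever $\chi(v)=1$. So Lemma 4.4 applies with $A=Cr^2$, where $C$ does not depend on $r$.

Since $\|w\|_5^2\ge N^2\|(1-\pi_N)w\|_4^2$, inequality (4.2) shows that
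$$\|w(\tau)\|_4^2\exp\Big(-\int_0^\tau(\Lambda-N^2\chi)\Big),$$
stopped at $\sigma$, is a supermartingale. On the event $\{\sigma<\infty\}$, its final value is at least $r^2e^{-\Xi}$. Thus, for every $A'$,
$$\mathbb P(\sigma<\infty)\le\mathbb P(\Xi>A')+e^{A'}r^{-2}\|z'-z\|_4^2.$$
This probability therefore tends to $0$ as $z'\to z$.

Since $f\in\mathcal C$, Lemma 4.4 gives, for all $\tau$,
$$|\mathfrak P_\tau f(z')-\mathfrak P_\tau f(z)|\le Cr+r+2\mathbb P(\sigma<\infty).$$
Let $z'\to z$, and then $r\to0$. ∎

### Proof of Proposition 4.3

Choose $N$ and $\varepsilon\in(0,1)$ so that the path
$$z(\tau)=z-(1-\varepsilon)\frac\tau h\,\pi_Nz,\qquad0\le\tau\le h,$$
ends at a point of $X^4$ norm less than $r/2$. Put $r'=\frac12\min(r,\varepsilon|z_1|,\dots,\varepsilon|z_N|)$.

Let $v'$ start at $z$ and solve (3.8) with the additional drift $\dot z$. Put $w=v'-z(\tau)$ and $\sigma=h\wedge\inf\{\tau:\|w\|_4\ge r'\}$. Then
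$$dw=\big(\partial^2w+\partial^2z(\tau)+\bar F(v')\big)d\tau+\bar B(v')\,dW.$$
So $\mathbb E\|w(\sigma)\|_4^2\le Ch$, with $C$ independent of $h$. If $Ch<r'^2$, then with positive probability $\sigma=h$ and $\|v'(h)\|_4<r$.

Before $\sigma$, the first $N$ coordinates of $v'$ have modulus at least $r'$. Lemmas 4.5 and 4.4 therefore apply, and the equivalence of $\tilde{\mathbb P}$ and $\mathbb P$ gives the result. ∎

## 5. The inviscid limit

### Randomization of the angles

**Lemma 5.1.** *Let $\alpha_j\to0$, and let $v^{\alpha_j}$ start at points converging in $X^\infty$ to $z\in\mathcal G$. Put $h_j=\ell\alpha_j^{2/3}$, with $\ell>0$. If $G\in C_b(X^\infty)$ satisfies $G\circ R_\theta=e^{ik\cdot\theta}G$, then*
$$\limsup_j|\mathbb EG(v^{\alpha_j}(h_j))|\le\sup|G|\,\exp\big(-\ell^3\bar q_k(z)/6\big).$$

*Proof.* We drop the index $j$. By Proposition 3.3(i), $a(h\,\cdot)$ converges in probability to the constant path $z$, uniformly on $[0,1]$. Hence $G(v(h))-e^{ik\cdot\theta(h)}G(z)\to0$ in probability.

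Apply (3.1) to $g=k\cdot\omega$. This gives
$$k\cdot\theta(h)=\frac h\alpha\,g(v(0))+\frac1\alpha\int_0^h(h-\tau)\mathcal Lg\,d\tau+\frac1\alpha\int_0^h(h-\tau)\,dM.$$
The first term is deterministic. The second tends to $0$ in probability by (C2), because $h^2/\alpha\to0$. The third is the final value of a continuous local martingale with quadratic variation
$$\ell^3\int_0^1(1-r)^2\,q_g\big(R_{\theta(hr)}a(hr)\big)\,dr.$$
Since $\alpha/h\to0$ and $z\in\mathcal G$, Lemma 3.1 shows that this converges in probability to $\ell^3\bar q_k(z)/3$. By the martingale central limit theorem, the third term converges in law to a centred Gaussian with that variance. The claim follows from the characteristic function of this Gaussian. ∎

### Proof of Theorem 1.2

Set $\mu=\Psi_*\nu$. Since $\nu$ is rotation invariant, $\mu$ is invariant under the Hamiltonian flow. We prove part 2. Write $v^j=\Phi(u_j)$, in slow time, and $\tau_j=\alpha_jt_j$.

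**1. The actions.** Let $f\in\mathcal C$ and $T>0$. By (C1), along a subsequence the laws of $v^j(\tau_j-T)$ converge to a measure $\nu_T$. These limits lie in a tight family that does not depend on $T$.

The Markov property and Proposition 3.4 give $\mathbb Ef(v^j(\tau_j))\to\int\mathfrak P_Tf\,d\nu_T$ along that subsequence. Letting $T\to\infty$ and using Theorem 4.1, we obtain
$$\mathbb Ef(v^j(\tau_j))\to\int f\,d\nu.$$
Thus every limit point $\nu'$ of the laws of $v^j(\tau_j)$ has rotation average $\nu$. In particular, $\nu'(\mathcal G)=1$. This holds for any sequence $\tau_j\to\infty$.

**2. The angles.** Let $G$ and $h_j$ be as in Lemma 5.1. Pass to a further subsequence along which the laws of $v^j(\tau_j-h_j)$ converge. By the first step, their limit has rotation average $\nu$ and is carried by $\mathcal G$.

Apply the Markov property at time $\tau_j-h_j$, together with Skorokhod's theorem and Lemma 5.1. We get
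$$\Big|\int G\,d\nu'\Big|\le\sup|G|\int\exp(-\ell^3\bar q_k/6)\,d\nu.$$
The right side tends to $0$ as $\ell\to\infty$, so $\int G\,d\nu'=0$.

For $f\in C_b(X^\infty)$, the nonconstant Fourier coefficients of the continuous function $\theta\mapsto\int f\circ R_\theta\,d\nu'$ are integrals of this form. That function is therefore constant. Hence $\nu'$ is rotation invariant, and $\nu'=\nu$. This proves part 2, and with it part 1.

**3. Qualitative properties.** The first assertion of part 3 is Theorem 4.1. By (1.4), translations are rotations, so they preserve $\mu$.

The generator of (3.8) is the average of $\mathcal L$ under conjugation by rotations. It does not change if we first average $\mathcal L$ over translations. This replaces both $b_m^2$ and $b_{-m}^2$ by their mean, which proves the last assertion. ∎

## 6. The KdV equation

We now prove Theorem 1.4. By Kappeler and Pöschel [10], KdV has a canonical Birkhoff map $\Phi$. It is an analytic diffeomorphism from $H^s$ to $X^s$ for every integer $s\ge0$, and it takes the flow to $\dot v_n=i\omega_nv_n$.

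The frequencies are rotation invariant and analytic on $X^1$. They have the expansion [10, §14]
$$\omega_n=\omega_n(0)+c|v_n|^2+O(\|v\|_1^4),\qquad c\ne0.\tag{6.1}$$
The Hamiltonian $\|u\|^2$, which generates translations, is a constant multiple of $\sum n|v_n|^2$ [10, Appendix E]. This gives (1.4), after a complex conjugation of the coordinates if necessary.

By [16, §1], equation (1.3) is well posed. All Sobolev moments of its solutions are bounded uniformly in $\alpha$ and $t$, for initial data in a bounded subset of $H^\infty$. Its stationary measures satisfy the same bounds. This gives (C1) and the tightness of the stationary measures.

The polynomial conservation laws of KdV control the Sobolev norms. Applying (3.1) and Doob's inequality to them gives (C2).

It remains to prove Propositions 3.3(ii), 4.2 and 4.3. We use no bounds on $\Phi$ at infinity.

### Absence of resonances

The map $d\Phi(u)$ is onto and no $b_m$ vanishes. So $p_n$ is positive, and it is bounded below on compact sets. By (3.4) and (C2), $a_n\ne0$ almost everywhere.

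Let $g$ be rotation invariant and analytic on $X^1$. Inequality (3.7) holds with $\underline q=\min_\theta q_g\circ R_\theta$, which is positive wherever $dg\ne0$. So $a$ spends zero time in $\{g=0,\ dg\ne0\}$.

Suppose that $g\not\equiv0$, and let $\mathsf Y_n=|v_n|\,\partial/\partial|v_n|$. At a point $z$ with no zero coordinate, some derivative $\mathsf Y_{n_1}\cdots\mathsf Y_{n_l}g$, with $l\ge0$, is nonzero. Otherwise, by analyticity, $g$ would vanish at every point obtained from $z$ by rescaling and rotating finitely many coordinates. Such points are dense in $X^1$.

If $g(z)=0$, take such a derivative of minimal order. Then $z\in\{g'=0,\ dg'\ne0\}$, where $g'$ is a derivative of one order less. There are countably many such functions $g'$, and all are rotation invariant and analytic. Hence $g(a)\ne0$ almost everywhere.

Apply this to $k\cdot\omega$ and to $\mathsf Y_n(k\cdot\omega)$, where $k_n\ne0$. By (6.1), neither function vanishes identically. Thus $k\cdot\omega(a)\ne0$ and $\bar q_k(a)>0$ almost everywhere, which is Proposition 3.3(ii).

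### An approximate inverse of the noise

For $v\in X^\infty$, $y\in X^5$ and an integer $N'$, define $\phi=\phi_{N'}(v,y)\in\mathcal U$ by
$$\sum_m\phi_m(\theta)b_me_m=\pi_{N'}\,d\Psi(R_\theta v)[R_\theta y].$$
Let $K\subset X^\infty$ be compact and rotation invariant. There are $r_0,C>0$ such that, for $v\in K$ and $\|w\|_4\le r_0$, inequality (4.1) holds with $\Lambda=C$, and
$$\|\phi\|\le Ce^{N'^\varkappa}\|y\|_4,\qquad\|\bar B(v+w)\phi-y\|_4\le C\Big(\|w\|_4\|y\|_4+\frac{\|y\|_5}{N'}\Big).\tag{6.2}$$
Indeed, $d\Psi$ is bounded on $K$ at the levels $s=4$ and $s=5$. The map $d\Phi\circ\Psi$ is bounded and Lipschitz on the $X^4$ balls of radius $r_0$ centred in $K$. Finally, $\bar B(v)\phi$ would equal $y$ without the projection $\pi_{N'}$.

### Proof of Proposition 4.2 for KdV

Let $v$ solve (3.8) with $v(0)=z$, and let $\varepsilon>0$. Take $K$ from (C2), with $T=1$. Choose $l$ with $l(2-\varkappa)>1$, and put $N(\tau)=\lceil(1-\tau)^{-l}\rceil$ for $0\le\tau<1$.

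Let $v'=v+w$ start at $z'$ and solve (3.8) with the additional drift $\bar B(v')\phi$, where
$$\phi=\phi_{AN}(v,-N^2\pi_Nw)$$
and $A$ is an integer. Let $\sigma\le1$ be the first time at which $v$ leaves $K$ or
$$\|w\|_4^2\ge r^2\exp\Big(-\frac12\int_0^\tau N^2\Big).$$
We put $\sigma=1$ if there is no such time.

Fix $A$ large and let $r$ be small. By (6.2), the additional drift differs from $-N^2\pi_Nw$ by at most $\frac14N^2\|w\|_4$. Then (4.2) gives
$$d\|w\|_4^2\le\big(C-\tfrac12N^2\big)\|w\|_4^2\,d\tau+dM.$$
By the supermartingale inequality,
$$\mathbb P(\sigma<1)\le\varepsilon+e^Cr^{-2}\|z'-z\|_4^2.$$
The cost of the control satisfies
$$\int_0^\sigma\|\phi\|^2d\tau\le Cr^2\int_0^1N^4\exp\Big(2(AN)^\varkappa-\frac12\int_0^\tau N^2\Big)d\tau.$$
The last integral is finite because $2l-1>l\varkappa$, and it does not depend on $r$.

Apply Lemma 4.4 with $\Omega=0$. On the event $\{\sigma=1\}$ we have $w(\tau)\to0$ as $\tau\to1$, so $\tilde v(1)=v(1)$. The laws at time $1$ of the solutions starting at $z$ and $z'$ are thus at total variation distance at most $C'r+\mathbb P(\sigma<1)$.

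Let $z'\to z$, then $r\to0$, then $\varepsilon\to0$. The Markov property extends the bound to all $\tau\ge1$. ∎

### Proof of Proposition 4.3 for KdV

Put $z(\tau)=(1-\tau/h)z$, and let $K$ be the union of the rotations of this segment. We may assume that $r\le r_0$. Let $v'$ start at $z$ and solve (3.8) with the additional drift $\bar B(v')\phi_{N'}(z(\tau),-z/h)$.

Put $w=v'-z(\tau)$ and $\sigma=h\wedge\inf\{\tau:\|w\|_4\ge r\}$. By (6.2), before time $\sigma$,
$$d\|w\|_4^2\le C\big(1+h^{-1}\|w\|_4^2+h^{-1}N'^{-2}\big)d\tau+dM.$$
Gronwall's lemma gives $\mathbb E\|w(\sigma)\|_4^2\le C(h+N'^{-2})$. This is less than $r^2$ when $h$ is small and $N'$ is large. Then, with positive probability, $\sigma=h$ and $\|v'(h)\|_4<r$. Lemma 4.4 completes the proof, and with it the proof of Theorem 1.4. ∎

## 7. Appendix

### The Birkhoff map is tempered on $H^1$

Fix $u\in H^1$ and write $L=L_u$. In this section $P$ denotes polynomials in $\|u\|_1$. We show that $h\mapsto\Phi(u+h)$ extends holomorphically to the complex ball $\|h\|_1<1/P$, with $X^1$ norm at most $P$. Cauchy's estimates then bound all the derivatives. Analyticity itself is known [6]; we need the size of the ball and of the bound.

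**Step 1: diagonalization.** We use Friedrichs' method [4]. For a bounded operator $Y$, let $[Y]$ be its diagonal part in the basis $(f_n)$. Choose $\varphi\in L^1(\mathbb R)$ such that $\int\varphi(t)e^{itx}dt$ equals $1/x$ for $|x|\ge1$ and vanishes at $x=0$. Put
$$JY=\int\varphi(t)\,e^{itL}Ye^{-itL}\,dt.$$
The eigenvalues of $L$ are at least $1$ apart. So $JY$ has zero diagonal, and $L(JY)-(JY)L=Y-[Y]$. Both $JY$ and its adjoint have norm at most $C\|Y\|$, on $L^2$ and on the domain of $L$ with the graph norm.

For complex $h$ with $\|h\|_1\le c$, where $c$ is a small absolute constant, the equation
$$Y=T_h+T_hJY-(JY)[Y]$$
is solved by contraction. The solution is holomorphic in $h$, and $\|Y\|\le C\|h\|_1$. The operator $U=I+JY$ is close to the identity and satisfies
$$L_{u+h}U=U(L-[Y]).$$
Thus the vectors $g_n=Uf_n$ are eigenvectors of $L_{u+h}$, and $\langle g_n|f_n\rangle=1$. Their eigenvalues $\lambda_n'$ satisfy $|\lambda_n'-\lambda_n|\le C\|h\|_1\le1/8$.

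Define the holomorphic functions
$$\zeta_n=\langle U^{-1}1|f_n\rangle,\qquad\xi_n'=\langle(u+h)Sg_{n-1}|1\rangle,\qquad s_n'=\langle U^{-1}Sg_{n-1}|f_n\rangle.$$
We have $\|L_{u+h}^21\|\le P$. Also, $\xi'_n=\langle f_{n-1}|U^*S^*\Pi(u+\bar h)\rangle$, and the vector on the right has graph norm at most $P$. Since $n\le\lambda_n+\Gamma$, it follows that
$$\sum n^4|\zeta_n|^2\le P,\qquad\sum|\xi_n'|\le C\Big(\sum n^2|\xi_n'|^2\Big)^{1/2}\le P.\tag{7.1}$$

**Step 2: the normalizing factors.** The argument that gave (2.2) now gives
$$(\lambda_p'-\lambda_{n-1}'-1)\langle U^{-1}Sg_{n-1}|f_p\rangle=-\xi_n'\zeta_p.\tag{7.2}$$
For $p\ne n$, the first factor has modulus at least $3/4$. Hence
$$\|Sg_{n-1}-s_n'g_n\|\le C|\xi_n'|.$$
At $h=0$, this and $s_n>0$ give $\|Sf_{n-1}-f_n\|\le C|\xi_n|$. Pairing $Sg_{n-1}-s_n'g_n$ with $Sf_{n-1}$, we find
$$|1-s_n'|\le C(|\xi_n'|+|\xi_n|).$$

Put $s_0'=\zeta_0$ and $s_0=\sqrt{\kappa_0}$. By (7.1), the sequence $(s_n'-s_n)_{n\ge0}$ is bounded by $P$ in $\ell^1$. It vanishes at $h=0$, so Schwarz's lemma improves the bound to $P\|h\|_1$.

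By Lemma 2.2(1) and (2.1), $s_n\ge1/P$. On a ball of radius $1/P$, the functions
$$\vartheta_n=\sum_{p=0}^n\log(s_p'/s_p)$$
are therefore holomorphic and bounded by $1$.

Taking $p=n$ in (7.2) gives $\gamma_n':=\lambda_n'-\lambda_{n-1}'-1=-\xi_n'\zeta_n/s_n'$. So $\sum|\gamma_n'|\le P$, and Schwarz's lemma gives $\sum|\gamma_n'-\gamma_n|\le P\|h\|_1$.

Define $\kappa_n'$ by the formula in (B2), with primes. The changes in the factors of the product add up to at most $P\|h\|_1$, and each factor is at least $(1+\Gamma)^{-1}$ at $h=0$. Thus $\log(\kappa_n'/\kappa_n)$ is holomorphic and bounded by $1$ on a ball of radius $1/P$, uniformly in $n$.

**Step 3: conclusion.** For real $h$, the normalized eigenfunctions of $L_{u+h}$ are $c_ng_n$, with $|c_n|=\|g_n\|^{-1}$. The conditions in (B1) become $s_0'/c_0>0$ and $c_{n-1}s_n'/c_n>0$. So $\arg c_n=\operatorname{Im}\vartheta_n$. Since $1=\sum\zeta_ng_n$, we obtain
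$$\Phi_n(u+h)=(\kappa_n')^{-1/2}\,\|g_n\|\,e^{-i\operatorname{Im}\vartheta_n}\,\zeta_n.$$
For complex $h$, replace $\|g_n\|$ by $\langle g_n(h)|g_n(\bar h)\rangle^{1/2}$. Likewise, replace $\operatorname{Im}\vartheta_n$ by $\big(\vartheta_n(h)-\overline{\vartheta_n(\bar h)}\big)/2i$. Both expressions are holomorphic and uniformly bounded.

By (2.1), the resulting extension satisfies $|\Phi_n(u+h)|\le P\sqrt n\,|\zeta_n|$. By (7.1), its $X^1$ norm is at most $P$. ∎
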